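\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[On the highest waves of the Whitham equation]
{On the highest waves of the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The steady Whitham equation $\mu\phi-\phi^2=K\star\phi$ has cusped waves of greatest
height. Ehrnstr\"om and Wahl\'en conjectured that these waves are convex between their
crests, and a convex wave of period $2\pi$ has been constructed with computer assistance.
We prove that for every period, and also in the solitary case, there is up to Galilean
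symmetry exactly one even highest wave that decreases from crest to trough, and that this
wave is strictly convex between crests. Moreover, the highest solitary wave is a positive
superposition of Gaussians. Uniqueness and convexity are also proved for the
Burgers--Hilbert equation. The starting point is the square root expansion with which
Carlen, Jauslin, Lieb and Loss solved the inequality $f\geqslant f\star f$. No computer
assistance is needed.
\end{abstract}

\maketitle

This paper is about the waves of greatest height among the solutions of
\begin{equation}\label{whit}
\mu\phi(x)-\phi(x)^2=K\star\phi(x),\qquad x\in\R ,
\end{equation}
where $\int_\R K(x)e^{-i\xi x}\dd x=m(\xi):=\sqrt{\tanh\xi/\xi}$. Such a $\phi$ travels with
speed $\mu$ under Whitham's shallow water model $\phi_t+(K\star\phi+\phi^2)_x=0$ \cite{W67}.
Fix $\ell\in(0,\infty]$. A \emph{highest wave} is a continuous, even, non-constant solution of
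\eqref{whit} that is non-increasing on $[0,\ell)$, satisfies $\phi(0)=\mu/2$, and has period
$2\ell$ if $\ell<\infty$, or tends to $0$ at infinity if $\ell=\infty$.

Completing the square in \eqref{whit} eliminates the speed: the function $u=\mu/2-\phi$ satisfies
\begin{equation}\label{prof}
u^2=Gu,\qquad\text{where}\qquad Gu(x):=K\star u(x)-K\star u(0).
\end{equation}
We call $u$ a \emph{profile} if it is a bounded, continuous, even, non-zero solution of
\eqref{prof} that is non-decreasing on $[0,\ell)$, and has period $2\ell$ if $\ell<\infty$. Then
$u(0)=0$, and $u\leqslant1$ because $K$ is a probability density. Conversely, if $u$ is a
profile, $\mu/2-u$ solves \eqref{whit} exactly when $(1-\mu)^2=1-4K\star u(0)$. For $\ell<\infty$,
averaging \eqref{prof} shows that the right side is the mean of $(1-2u)^2$, so it lies in
$(0,1)$. Each profile then gives two highest waves, one with $0<\mu<1$ and its image under the
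Galilean symmetry $(\phi,\mu)\mapsto(\phi+1-\mu,2-\mu)$. For $\ell=\infty$, letting $x\to\infty$
in \eqref{prof} shows that each profile gives one highest wave, with $\mu=2u(\infty)$.

Near the origin, $K(x)$ behaves like $\kappa|x|^{-1/2}$ with $\kappa:=(2\pi)^{-1/2}$. If $K$ is
replaced by this power, \eqref{prof} has the explicit solution $u=\sqrt{\pi|x|/8}$, which is
concave on each side of a cusp. Whitham predicted that \eqref{whit} has a cusped highest wave.
Ehrnstr\"om and Wahl\'en \cite{EW19} proved this in the periodic case, and highest solitary waves
were found in \cite{TWW22,ENW23}. Two conjectures were made in \cite{EW19}: that
$u\sim\sqrt{\pi|x|/8}$ at the crest, and that the wave is convex between crests. The first was
proved in \cite{EMV}. The second is the counterpart of Stokes' convexity conjecture for the
Euler equations, on which see \cite{PT04}. The closest result is due to Enciso,
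G\'omez-Serrano and Vergara \cite{EGV18}, who constructed a convex highest wave of period $2\pi$ by a
computer-assisted argument; we understand that they have also announced a computer-assisted
proof of uniqueness at that period. We are not aware of any result on convexity or uniqueness
for other periods, or for the solitary wave.

We settle both questions for all $\ell\in(0,\infty]$: \emph{there is exactly one profile, and the
corresponding highest waves satisfy $\phi''>0$ on $(0,2\ell)$.} This is the content of
Theorems~\ref{theo:convex} and~\ref{theo:unique}. In particular, the highest waves of
\cite{EW19,TWW22,ENW23} are convex between crests.

Our point of departure is an idea of Carlen, Jauslin, Lieb and Loss \cite{CJLL21}. They write
$f\geqslant f\star f$ as $\widehat f-\widehat f^{\,2}=\widehat w$ with $w\geqslant0$, regard $w$ as given, and
solve the quadratic equation. The relevant root is $\widehat f=\frac12-\frac12\sqrt{1-4\widehat w}$, and
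\begin{equation}\label{series}
1-\sqrt{1-t}=\sum_{n=1}^\infty c_nt^n,\qquad c_n>0,\qquad \sum_{n=1}^\infty c_n=1 ,
\end{equation}
so that positivity passes from $w$ to $f$. Equation \eqref{whit} is the same quadratic equation,
with $\phi/\mu$ in place of $\widehat f$, and highest waves correspond to their critical case
$\widehat f(0)=\frac12$. Here the right side depends on the unknown, so we look for fixed points of
$u\mapsto\sqrt{Gu}$ in a cone that the square root preserves. With \eqref{series} this gives
Theorem~\ref{theo:series}. To reach the cone of concave functions, we follow the square root by
taking the least concave majorant, and then show that at a fixed point this extra step does
nothing. (Envelopes are a familiar device for proving convexity of solutions of elliptic equations;
see \cite{ALL97}.) Uniqueness turns out to be a consequence of concavity.

We use two results of \cite{EW19}. The first \cite[Section 2]{EW19} is that
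\begin{equation}\label{CM}
K(x)=\int e^{-s|x|}\dd\nu(s),\qquad \nu\geqslant0\ \text{ a measure supported in }[\pi/2,\infty).
\end{equation}
The second \cite[Theorem 5.1]{EW19} is that a bounded continuous solution $\phi\leqslant\mu/2$ of
\eqref{whit} is smooth on every open set on which $\phi<\mu/2$. We also write
\begin{equation}\label{Jdef}
K(x)=\kappa|x|^{-1/2}-J(x),\quad J(x)=\frac1\pi\int_0^\infty b(\xi)\cos(x\xi)\dd\xi,\quad
b(\xi)=\frac{1-\sqrt{\tanh\xi}}{\sqrt\xi}.
\end{equation}
As a product of positive, convex, decreasing functions, $b$ is convex and decreasing. Hence
$J\geqslant0$ by P\'olya's criterion, and $K\leqslant\kappa|x|^{-1/2}$.

Let $H=K$ if $\ell=\infty$. Otherwise, let $H$ be the periodization $\sum_n K(\cdot+2n\ell)$
minus its value at $\ell$. By \eqref{CM}, for $0<x<2\ell$,
\begin{equation}\label{Hform}
H(x)=\int\frac{\cosh s(\ell-x)-1}{\sinh s\ell}\dd\nu(s)=K(x)-K(\ell)+R(x)-R(\ell),
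\end{equation}
where $R(x)=\int 2(e^{2s\ell}-1)^{-1}\cosh(sx)\dd\nu(s)$. For all $\ell$, therefore, $H$ is decreasing
with $0<H\leqslant K$ on $(0,\ell)$, and $H'',H^{(4)},\dots$ are positive on $(0,2\ell)$. For
$x,y\in(0,\ell)$ define the symmetric kernel $k(x,y)=H(x-y)-H(x+y)$. If $y<x$,
\begin{equation}\label{kform}
k(x,y)=\int 2\sinh(sy)\,\frac{\sinh s(\ell-x)}{\sinh s\ell}\dd\nu(s),
\end{equation}
where the fraction means $e^{-sx}$ when $\ell=\infty$. Thus $k$ is positive and increases with
$\ell$. When $\ell<\infty$ there is a $c>0$ such that
\begin{equation}\label{klow}
k(x,y)\geqslant c\,y(\ell-x)\qquad\text{for }0<y<x<\ell .
\end{equation}

Functions on $[0,\ell)$ are always extended to be even and, if $\ell<\infty$, $2\ell$-periodic. If $u$
is bounded, continuous and non-decreasing on $[0,\ell)$, then $Gu$ is locally absolutely continuous, and
\begin{equation}\label{Gprime}
(Gu)'(x)=\int_0^\ell k(x,y)\dd u(y)\qquad\text{for a.e. }x\in(0,\ell).
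\end{equation}
It follows that a profile is strictly increasing and absolutely continuous on $[0,\ell)$, and that
its derivative $v=u'$ satisfies
\begin{equation}\label{eig}
2u(x)v(x)=\int_0^\ell k(x,y)v(y)\dd y>0\qquad\text{for a.e. }x\in(0,\ell).
\end{equation}

Two cones will be needed. Let $\cC$ consist of the bounded continuous functions that vanish at $0$
and are concave and non-decreasing on $[0,\ell)$. For $\ell<\infty$, let $\cP$ consist of the functions
\[
u(x)=\sum_{n=1}^\infty a_n\Big(1-\cos^{2n}\frac{\pi x}{2\ell}\Big),\qquad a_n\geqslant0,\qquad\sum_{n=1}^\infty a_n<\infty .
\]
The compactness argument is the same for both, and is postponed to Lemma~\ref{lem:fix}.

\begin{theorem}\label{theo:series}
For every $\ell<\infty$ there is a profile in $\cP$. For $\ell=\infty$ there is a profile of the form
$u(x)=\int(1-e^{-\lambda x^2})\dd\sigma(\lambda)$, where $\sigma$ is a finite positive measure on $(0,\infty)$.
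\end{theorem}

\begin{proof}
Let $\ell<\infty$ and $p(x)=\cos^2(\pi x/2\ell)$. Then
\[
-(p^n)''=(\pi/\ell)^2\big(n^2p^n-n(n-\tfrac12)p^{n-1}\big).
\]
By induction on $n$, $(s^2-\partial^2)^{-1}p^n$ is a polynomial of degree $n$ in $p$ with non-negative
coefficients. By \eqref{CM}, convolution with $K$ is the operator $\int2s(s^2-\partial^2)^{-1}\dd\nu(s)$, so
the same is true of $K\star p^n$. Hence for non-zero $u\in\cP$ we have $Gu=\beta(1-F)$, where $\beta>0$
and $F$ is a power series in $p$ whose coefficients are non-negative and sum to $1$. Every power
$F^n$ is a series of the same kind, and so by \eqref{series}
\[
\sqrt{Gu}=\sqrt\beta\,\sum_{n=1}^\infty c_n(1-F^n)\in\cP .
\]
Lemma~\ref{lem:fix}(i) now provides a non-zero $u_\ell\in\cP$ with $u_\ell=\sqrt{Gu_\ell}$. This is a profile.

By Lemma~\ref{lem:fix}(ii), along some sequence $\ell\to\infty$ these profiles converge locally uniformly
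to a profile $u$ with $\ell=\infty$. The function $1-u_\ell\geqslant0$ is a completely monotone function of
$\tau_\ell(x)=-(2\ell/\pi)^2\log p(x)$, and $\tau_\ell(x)\to x^2$ locally uniformly. Pointwise limits of
completely monotone functions are completely monotone. Thus $1-u(\sqrt\tau)$ is completely monotone,
and it is continuous at $\tau=0$. Bernstein's theorem gives the stated representation.
\end{proof}

\begin{theorem}\label{theo:convex}
For every $\ell\in(0,\infty]$ there is a profile that is smooth with $u''<0$ on $(0,2\ell)$. It satisfies
$u(x)\leqslant A\sqrt{|x|}$, with $A$ independent of $\ell$.
\end{theorem}

\begin{proof}
Each $u\in\cC$ has the form $u(x)=\int\min\{x,y\}\dd z(y)$ for a positive measure $z$ on $(0,\ell]$ with no
mass at infinity, determined by $u'(x)=z((x,\ell])$ a.e. Let $\Phi$ be the even function with
$\Phi''=H$ and $\Phi(0)=\Phi'(0)=0$. By \eqref{Gprime}, $Gu=\int g_y\dd z(y)$ on $[0,\ell)$, where
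\begin{equation}\label{gy}
g_y(x):=\int_0^x\!\!\int_0^y k(a,a')\dd a'\dd a=2\Phi(x)+2\Phi(y)-\Phi(x+y)-\Phi(x-y).
\end{equation}
Primes on $g_y$ denote derivatives in $x$. We shall use the positive increasing function $M$ and the
operator $D$ given by
\begin{equation}\label{MD}
M(x):=\Phi'(x)-xH(x)=-\int_0^xaH'(a)\dd a,\qquad D:=x^2\partial_x^2-2x\partial_x+2 .
\end{equation}
Note that $Dx^\alpha=(\alpha-1)(\alpha-2)x^\alpha$ and $(Df)'=x^2f'''$. The theorem rests on the following fact.

\medskip
\noindent\emph{Claim. Let $0\neq u\in\cC$ and $r=u^2-Gu$. Let $x\in(0,\ell)$ be a point near which $u$ is $C^2$, and
at which $u''(x)=0$. If $xr'(x)=r(x)\geqslant0$, then $r''(x)>0$.}
\medskip

Near $x$ the measure $z$ has a continuous density, $H$ is locally integrable, and $g_y'$ and $g_y''$ are
$O(y^2)$ as $y\to0$. So $Gu$ is $C^2$ near $x$, and we may differentiate twice under the integral.
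Everything below is evaluated at $x$. Put
\[
v=u'(x)=\int_{y>x}\dd z,\qquad U=u(x)-xv=\int_{y<x}y\dd z,\qquad S=\int_{y<x}y^2\dd z .
\]
For $y<x$, the positivity of $k$ and the convexity of $\Phi$ and of $H''$ give
\begin{equation}\label{small}
g_y\leqslant2\Phi(y),\qquad g_y'>0,\qquad -g_y''=H(x+y)+H(x-y)-2H(x)\geqslant y^2H''(x)>0 .
\end{equation}
For $x<y\leqslant\ell$, expanding $\Phi$ about $y$ gives $g_y(x)=2\Phi(x)-\sum_{n\geqslant1}d_n(y)x^{2n}$, with
$d_n(y)=2H^{(2n-2)}(y)/(2n)!\geqslant0$ and $d_2(y)>0$. Therefore, for $y>x$,
\begin{equation}\label{large}
g_y'-xg_y''>2M,\qquad Dg_y\leqslant2D\Phi=2\int_0^xa^2H'(a)\dd a<0,\qquad g_y''\leqslant2H .
\end{equation}

Suppose that $r''(x)\leqslant0$. We draw three conclusions. First, $xr''-r'\leqslant0$. Since $u''(x)=0$ and
$z\neq0$, \eqref{small} and \eqref{large} yield
\[
0\geqslant xr''-r'=-2vU+\int(g_y'-xg_y'')\dd z>2v(M-U),
\]
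and hence
\begin{equation}\label{one}
U>M .
\end{equation}
Second, $Dr=x^2r''\leqslant0$ and $D(u^2)=2U^2$, so by \eqref{large},
\begin{equation}\label{two}
2U^2\leqslant\int_{y<x}Dg_y\dd z .
\end{equation}
Third, $0\geqslant r''=2v^2-\int g_y''\dd z\geqslant2v^2-2Hv+H''S$, and minimizing over $v$,
\begin{equation}\label{three}
H''S\leqslant\tfrac12H^2 .
\end{equation}

By Lemma~\ref{lem:kernel} below, at least one of the following holds at $x$:
\begin{align}
&Dg_y(x)\leqslant2yM(x)\quad\text{for all }0<y<x,\tag{A}\label{A}\\
&9M(x)^3H''(x)\geqslant32\kappa^2H(x)^2 .\tag{B}\label{B}
\end{align}
If \eqref{A} holds, then \eqref{two} gives $U^2\leqslant MU$, contrary to \eqref{one}. Suppose that \eqref{B}
holds. Since $H\leqslant\kappa|x|^{-1/2}$ on $(0,\ell)$, \eqref{small} gives
$Dg_y\leqslant4\Phi(y)\leqslant\frac{16}3\kappa y^{3/2}$ for $y<x$. By \eqref{two} and the Schwarz inequality,
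$U^2\leqslant\frac83\kappa\sqrt{US}$. Thus $64\kappa^2S\geqslant9U^3>9M^3$, and \eqref{three} contradicts \eqref{B}.
The Claim is proved.

Now let $\ell<\infty$. By Lemma~\ref{lem:fix}(i) there is a non-zero $u\in\cC$ with $u\leqslant A\sqrt{|x|}$ that
equals the least concave majorant of $\sqrt{Gu}$ on $[0,\ell]$. Then $r=u^2-Gu\geqslant0$ and $r(0)=r(\ell)=0$.
Suppose that $r$ does not vanish identically, and let $(x_1,x_2)$ be a component of $\{r>0\}$. A least
concave majorant is affine on such an interval. The function $r(x)/x$ tends to $0$ at both endpoints; if
$x_1=0$ this is because $r\leqslant u^2=O(x^2)$. So it has an interior maximum, at which $xr'=r>0$ and
$r''=x(r/x)''\leqslant0$. This contradicts the Claim. Hence $r=0$, and $u$ is a profile.
Lemma~\ref{lem:fix}(ii) then provides a profile in $\cC$ for $\ell=\infty$, with the same bound.

In both cases $u$ is positive, and therefore smooth, on $(0,2\ell)$. The Claim, with $r=0$, shows that $u''$
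has no zero in $(0,\ell)$. If $\ell<\infty$, then \eqref{eig} and \eqref{klow} give $u'(x)\geqslant c(\ell-x)$ for $x$
just below $\ell$, with some $c>0$. Hence $u''(\ell)<0$, and the symmetry about $\ell$ completes the proof.
\end{proof}

\begin{theorem}\label{theo:unique}
For every $\ell\in(0,\infty]$ there is only one profile.
\end{theorem}

\begin{proof}
Let $u_1$ be the profile of Theorem~\ref{theo:convex}, let $z$ be its measure, and let $u_2$ be any profile.
The derivatives $v_i=u_i'$ are positive a.e.\ and integrable on $(0,\ell)$; all integrals below are over this
interval. By concavity, $v_1\leqslant u_1/x\leqslant Ax^{-1/2}$ and $u_1v_1\leqslant A^2$. By \eqref{eig} and the symmetry of $k$,
\begin{equation}\label{u1}
\int u_2v_1v_2=\frac12\iint k(x,y)v_1(x)v_2(y)\dd x\dd y=\int u_1v_1v_2<\infty .
\end{equation}
As $v_1$ is decreasing, $v_1(x)u_2(x)^2\leqslant2\int_0^xv_1u_2v_2$, which is bounded. Hence
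$u_2v_1^2\leqslant Cv_1^{3/2}$ is integrable.

Next we apply Schur's test. Multiply the inequality
\[
2v_1(x)v_1(y)\leqslant\frac{v_1(x)^2}{v_2(x)}\,v_2(y)+\frac{v_1(y)^2}{v_2(y)}\,v_2(x)
\]
by $k(x,y)$ and integrate. Using \eqref{eig} for both profiles, we get
\begin{equation}\label{u2}
\int u_1v_1^2\leqslant\int u_2v_1^2<\infty .
\end{equation}
Let $w=u_1-u_2$. Then \eqref{u1} says that $\int wv_1v_2=0$, and \eqref{u2} that $\int wv_1^2\leqslant0$. Subtracting,
$\int v_1ww'\leqslant0$, and this integral converges absolutely. Since $v_1(x)=z((x,\ell])$ and $w(0)=0$, Fubini's
theorem turns this into
\[
\frac12\int w(y)^2\dd z(y)\leqslant0 .
\]
Because $u_1$ is strictly concave, $z$ gives positive mass to every subinterval of $(0,\ell)$. So $w=0$.
\end{proof}

\begin{remark}
By Theorem~\ref{theo:unique}, the profiles of Theorems~\ref{theo:series} and~\ref{theo:convex} coincide, and by
Lemma~\ref{lem:fix}(ii) the periodic profiles converge to the solitary one as $\ell\to\infty$. The highest
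solitary wave is thus both strictly convex on $(0,\infty)$ and equal to $\int e^{-\lambda x^2}\dd\sigma(\lambda)$. In
particular $\phi(x)=\mu\int f(\xi)e^{-i\xi x}\dd\xi$ with $f>0$, and \eqref{whit} becomes
\[
f-f\star f=mf/\mu\geqslant0,\qquad \int_\R f(\xi)\dd\xi=\tfrac12 .
\]
So $f$ is one of the critical solutions of $f\geqslant f\star f$ studied in \cite{CJLL21}. We make no assertion about
waves that are lower than the highest, or that fail to be monotone from crest to trough.
\end{remark}

The Burgers--Hilbert equation is obtained from Whitham's by changing the symbol $m$ to $1/|\xi|$. A cusped
periodic wave for it was constructed, with computer assistance, in \cite{DG23}. For $\ell<\infty$, and after
multiplying $u$ by a constant, the equation for a profile is $u^2=Gu$ with
\begin{equation}\label{BH}
Gu(x)=\int_{-\ell}^\ell\big(H(x-y)-H(y)\big)u(y)\dd y,\qquad H(x)=-\log\Big|\sin\frac{\pi x}{2\ell}\Big| .
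\end{equation}

\begin{theorem}\label{theo:BH}
For every $\ell<\infty$, the equation $u^2=Gu$ with $G$ given by \eqref{BH} has exactly one profile, and this
profile is strictly concave on $(0,2\ell)$.
\end{theorem}

\begin{proof}
The first formula in \eqref{Hform} holds with $\dd\nu=s^{-1}\dd s$ on $(0,\infty)$. So \eqref{kform}--\eqref{eig},
\eqref{small} and \eqref{large} remain valid. On $(0,\ell)^2$ we have
$k\leqslant\log\frac{x+y}{|x-y|}\leqslant C(|x-y|^{-1/2}-(x+y)^{-1/2})$, and $Gu\leqslant Cu(\ell)$ for $u\in\cC$. Hence the proof of
Lemma~\ref{lem:fix}(i) applies to $\cC$, with $A$ now depending on $\ell$.

We show that \eqref{A} holds on all of $(0,\ell)$. Since $\theta\cot\theta$ is decreasing,
$M(x)/x\geqslant M(\ell)/\ell=\frac2\pi\int_0^{\pi/2}\theta\cot\theta\dd\theta=\log2$. On $(-2\ell,2\ell)$, $H(x)+\log|x|$ is a constant
plus a power series in $x^2$ with positive coefficients. As explained after \eqref{pows} below, its contribution
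to $Dg_y$ is non-positive. For $y<x$, the kernel $-\log|x|$ contributes to $g_y$ the function
$y^2(\frac32+\log\frac xy)$ minus a series of positive multiples of $x^{-2},x^{-4},\dots$. Hence
$Dg_y\leqslant2y^2\log\frac xy\leqslant2xy/e\leqslant2yM(x)$.

The Claim therefore holds, and it gives a profile in $\cC$ as before. It also shows that this profile is affine
on no subinterval of $(0,\ell)$, so it is strictly concave. The proof of Theorem~\ref{theo:unique} is unchanged.
\end{proof}

It remains to supply the two lemmas. The first provides the fixed points.

\begin{lemma}\label{lem:fix}
There is a constant $A$, independent of $\ell$, for which the following hold.

{\rm(i)} Let $\ell<\infty$. Either let $\cK=\cP$ and $Tu=\sqrt{Gu}$, or let $\cK=\cC$ and let $Tu$ be the least concave
majorant of $\sqrt{Gu}$ on $[0,\ell]$. Then $T$ has a non-zero fixed point in $\cK$ with $u(x)\leqslant A\sqrt{|x|}$.

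{\rm(ii)} Let $\ell_j\to\infty$, and let $u_j\leqslant A\sqrt{|x|}$ be profiles of period $2\ell_j$ belonging to $\cP$ or $\cC$. Then a
subsequence converges locally uniformly on $\R$ to a profile with $\ell=\infty$.
\end{lemma}

\begin{proof}
(i) In both cases $\cK$ is a closed convex cone in $C[0,\ell]$, and $T$ is continuous in the uniform norm. It maps
$\cK$ into itself; for $\cP$ this was shown in the proof of Theorem~\ref{theo:series}, and for $\cC$ it follows because
$Gu$ is continuous, non-decreasing and zero at the origin. For $u\in\cK$ and $v=u'$, the quotient $v(x)/x$ is
non-negative and non-increasing on $(0,\ell)$. This is clear for $\cC$, and for $\cP$ it follows from
$v=\frac\pi{2\ell}\sin\frac{\pi x}\ell\sum_nna_np^{n-1}$. Consequently $v(x)\leqslant2u(x)/x$.

Suppose that $u\in\cK$ and $u\leqslant A\sqrt x$, so that $v\leqslant2Ax^{-1/2}$. By convexity,
$|K'(x)|\leqslant2K(x/2)/x\leqslant Cx^{-3/2}$. Since $k$ increases with $\ell$,
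\[
k(x,y)\leqslant K(x-y)-K(x+y)\leqslant2C\big(|x-y|^{-1/2}-(x+y)^{-1/2}\big).
\]
The integral of the last bracket against $y^{-1/2}$ over $(0,\infty)$ equals $\pi$, so $(Gu)'\leqslant4\pi CA$. We take
$A=4\pi C$. Then $\sqrt{Gu}\leqslant A\sqrt x$, and as the right side is concave, $Tu\leqslant A\sqrt x$.

To stay away from the zero function we use the linear functional
\[
\Lambda(u)=\int_0^\ell\big(u(\ell)-u(x)\big)\dd x=\int_0^\ell xv(x)\dd x .
\]
From $u\leqslant A\sqrt x$ we get $\Lambda(u)\geqslant\int_0^\infty(u(\ell)-A\sqrt x)_+\dd x=u(\ell)^3/(3A^2)$. Since $v(x)/x$ is
non-increasing, $\int_0^{\ell/2}xv\dd x\geqslant\Lambda(u)/8$. Hence by \eqref{Gprime} and \eqref{klow},
$Gu(\ell)-Gu(\ell/2)\geqslant c\Lambda(u)$. Here and below, $c>0$ denotes various constants that depend only on $\ell$.

Let $h=\sqrt{Gu}$, so that $h\leqslant\sqrt{u(\ell)}$. The function that rises linearly from $h(\ell/2)$ to $h(\ell)$ on $[0,\ell/2]$
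and is constant afterwards is a concave majorant of $h$. It therefore lies above $Tu$, and it agrees with $Tu$ at
$\ell$. Thus for $u\neq0$,
\[
\Lambda(Tu)\geqslant\frac\ell4\big(h(\ell)-h(\ell/2)\big)\geqslant\frac\ell8\,\frac{Gu(\ell)-Gu(\ell/2)}{\sqrt{u(\ell)}}\geqslant c\,\Lambda(u)^{5/6}.
\]
So for small $\delta>0$, $T$ maps the set $\{u\in\cK:u\leqslant A\sqrt x,\ \Lambda(u)\geqslant\delta\}$ into itself. This set is convex,
and it is compact by the bound on $v$. For small $\delta$ it contains a multiple of $1-p$ or of $x$, as the case may be.
Schauder's theorem gives the fixed point.

(ii) The $u_j$ are bounded by $1$, and the bound on their derivatives makes them equicontinuous on $\R$. A
subsequence converges locally uniformly, and the limit solves \eqref{prof} by dominated convergence. Inserting
$v(y)\geqslant v(x)y/x$ for $y<x$ in \eqref{eig} gives $2u_j(x)\geqslant x^{-1}\int_0^xk(x,y)y\dd y$ for a.e.\ $x\in(0,\ell_j)$.
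The right side is positive and increases with $\ell_j$, so the limit is not zero.
\end{proof}

The second lemma is the only place where numerical information about Whitham's kernel enters.

\begin{lemma}\label{lem:kernel}
Let $\ell\in(0,\infty]$ and $\ell_*=\min\{\ell,\frac85\}$. Then \eqref{A} holds for $0<x\leqslant\ell_*/2$, and \eqref{B} holds for
$\ell_*/2\leqslant x<\ell$.
\end{lemma}

\begin{proof}
We begin with the function $J$ in \eqref{Jdef}. With $q=e^{-2\xi}$ we have
\[
\sqrt{\tanh\xi}=\frac{1-q}{\sqrt{1-q^2}}=e^{-\operatorname{artanh}q},
\]
and so $q-\frac12q^2\leqslant\sqrt\xi\,b(\xi)\leqslant q$. Also $b(\xi)\geqslant\xi^{-1/2}-1$, because $m\leqslant1$. It follows that
\begin{equation}\label{moments}
\frac1\pi\int_0^\infty\xi^2b\dd\xi\leqslant\frac{3\kappa}{16},\qquad
\frac1\pi\int_0^\infty\xi^4b\dd\xi\leqslant\frac{105\kappa}{256},\qquad J(0)\geqslant\frac1\pi .
\end{equation}
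In particular $-J'(x)\leqslant\frac3{16}\kappa x$ for $x>0$, and
\begin{equation}\label{K45}
K(\tfrac45)\leqslant\kappa(\tfrac45)^{-1/2}-\tfrac1\pi+\tfrac3{32}\kappa(\tfrac45)^2<0.152 .
\end{equation}
Moreover, for $0<x\leqslant2$,
\begin{align*}
-\pi J'(x)&\geqslant\int_0^\infty\xi^{1/2}e^{-2\xi}\sin(x\xi)\dd\xi-\frac x2\int_0^\infty\xi^{3/2}e^{-4\xi}\dd\xi\\
&=\Gamma(\tfrac32)\Big(\frac{\sin(\frac32\arctan\frac x2)}{(4+x^2)^{3/4}}-\frac{3x}{128}\Big)
\geqslant\Gamma(\tfrac32)\,x\Big(8^{-5/4}-\frac3{128}\Big)>0 ,
\end{align*}
where we used $\sin(\frac32\arctan\frac x2)\geqslant\sin(\arctan\frac x2)=x(4+x^2)^{-1/2}$. Hence
\begin{equation}\label{Kprime}
|K'(x)|\leqslant\tfrac12\kappa x^{-3/2}\qquad\text{for }0<x\leqslant2 .
\end{equation}

Next we bound $M$ from below. On $(-2\ell,2\ell)$, $H$ equals $\kappa|x|^{-1/2}-J+R$ up to a constant, where $R=0$ if
$\ell=\infty$. If $\ell<\infty$, then $R'$ is convex on $[0,\ell]$, $R'(0)=0$, and $R'(\ell)=|K'(\ell)|$ because $H'(\ell)=0$. Since
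$|K'|$ is decreasing, \eqref{Kprime} gives $R'(a)\leqslant a|K'(\ell)|/\ell\leqslant\frac12\kappa a\ell_*^{-5/2}$ for $0\leqslant a\leqslant\ell$. By \eqref{MD},
for $0<x\leqslant\ell_*/2$,
\begin{equation}\label{Mlow}
M(x)\geqslant\kappa\sqrt x\,\Big(1-\frac{x^{5/2}}{16}-\frac{(x/\ell_*)^{5/2}}6\Big)
\geqslant\kappa\sqrt x\,(1-0.0358-0.0295)>0.934\,\kappa\sqrt x .
\end{equation}

To prove \eqref{A}, let $0<y<x\leqslant\ell_*/2$ and $t=y/x$. By \eqref{gy}, $g_y$ depends linearly on the kernel $H$, and
a constant kernel contributes nothing. We treat the three parts of $H$ in turn. The kernel $x^{2n}$ contributes
to $g_y$ the polynomial
\begin{equation}\label{pows}
-\frac2{(2n+1)(2n+2)}\sum_{i=1}^{n}\binom{2n+2}{2i}x^{2i}y^{2n+2-2i},
\end{equation}
and $Dx^{2i}\geqslant0$. So a power series in $x^2$ with non-negative coefficients that converges on $(-2\ell,2\ell)$ makes a
non-positive contribution to $Dg_y$. This applies to $R$.

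The kernel $-\cos\xi x$ contributes $-2\xi^{-2}(1-\cos\xi x)(1-\cos\xi y)$ to $g_y$, and
\[
|D(1-\cos\xi x)|=\Big|\int_0^xa^2\xi^3\sin(\xi a)\dd a\Big|\leqslant\tfrac14\xi^4x^4 .
\]
By \eqref{moments}, the contribution of $-J$ to $Dg_y/(2y)$ is thus at most
$\frac{105}{2048}\kappa x^4y\leqslant0.019\,\kappa\sqrt x\,t$.

The kernel $\kappa|x|^{-1/2}$ contributes
\[
\kappa\big(\tfrac83y^{3/2}-y^2x^{-1/2}-\tfrac1{16}y^4x^{-5/2}-\cdots\big)
\]
to $g_y$. The omitted terms are negative multiples of negative powers of $x$, and they stay negative when $D$ is
applied. Altogether,
\[
\frac{Dg_y(x)}{2y\,\kappa\sqrt x}\leqslant\frac83\sqrt t-\frac{15}8t-\frac{63}{128}t^3+0.019\,t .
\]
The tangent to $t^3$ at $t=\frac25$ gives $t^3\geqslant0.48\,t-0.128$. So the right side is at most
\[
\frac83\sqrt t-2.09\,t+0.063\leqslant\frac{16}{9\cdot2.09}+0.063<0.92 .
\]
Together with \eqref{Mlow}, this proves \eqref{A}.

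To prove \eqref{B}, let $\ell_*/2\leqslant x<\ell$, and recall that $M$ increases and $H$ decreases. Suppose first that
$\ell>\frac85$. Then $M(x)\geqslant M(\frac45)>0.33$ by \eqref{Mlow}, and $H(x)\leqslant K(\frac45)<0.152$ by \eqref{K45}. Since $\nu$ is
supported in $[\pi/2,\infty)$, we have $H''\geqslant\frac{\pi^2}4H$. Hence
\[
\frac{9M^3H''}H>9(0.33)^3\,\frac{\pi^2}4>0.79>\frac{16}\pi\cdot0.152>32\kappa^2H .
\]
Suppose finally that $\ell\leqslant\frac85$. The inequality $\cosh\theta-1\leqslant\frac12\theta^2\cosh\theta$ and \eqref{Hform} give
$H''/H\geqslant2(\ell-x)^{-2}\geqslant8\ell^{-2}$. By \eqref{Hform} and \eqref{Kprime},
$H(x)\leqslant K(\ell/2)-K(\ell)\leqslant(\sqrt2-1)\kappa\ell^{-1/2}$, while $M(x)>0.934\,\kappa\sqrt{\ell/2}$ by \eqref{Mlow}. Hence
\[
\frac{9M^3H''}H>20\,\kappa^3\ell^{-1/2}>32(\sqrt2-1)\,\kappa^3\ell^{-1/2}\geqslant32\kappa^2H ,
\]
and \eqref{B} holds in this case too.
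\end{proof}

\end{document}
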